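\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{problem}[equation]{Problem}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\ls}{\mathbf{LS}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Gg}{\mathcal{G}}
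\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SLt}{\widetilde{SL}_2(\BR)}

\title{On the L--space conjecture for random 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The L--space conjecture predicts that an irreducible rational homology sphere fails to be an L--space exactly when it has a taut foliation, and exactly when its fundamental group is left--orderable. We prove the conjecture for almost all 3--manifolds: in every genus $g\ge 2$, a random Heegaard splitting has all three properties with probability exponentially close to one. The foliations come from a theorem on links, which gives an explicit region of surgeries with taut foliations and assumes no fibration. The orders come from representations to $\SLt$ which are close to the trivial one on both handlebodies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
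A rational homology sphere $Y$ is an L--space if $\dim\widehat{HF}(Y)=|H_1(Y)|$. Gorsky and N\'emethi \cite{GN} studied the set $\ls(L)$ of L--space surgeries on a link $L\subset S^3$. For a large class of two--component L--space links they showed that it lies on one side of the hyperbola $d_1d_2=l^2$, where $l$ is the linking number. Every closed oriented 3--manifold is a surgery on a link, so behind this lies the question of what prevents a 3--manifold from being an L--space. The expected answer is the following. All foliations in this paper are co--oriented.

\begin{conjecture}[\cite{BGW,Ju}]\label{conj}
For an irreducible rational homology sphere $Y$ the following are equivalent:
\begin{enumerate}
\item $Y$ is not an L--space;
\item $Y$ has a taut foliation;
\item $\pi_1(Y)$ is nontrivial and left--orderable.
\end{enumerate}
\end{conjecture}

The implication $(2)\Rightarrow(1)$ is a theorem \cite{OS,Bow,KR}. The conjecture holds for graph manifolds \cite{BC,HRRW} and, in particular, for links of surface singularities \cite{Ne}. For hyperbolic manifolds the evidence comes from special families and from Dunfield's census \cite{Dun}, nearly half of which consists of L--spaces. Here we consider a typical 3--manifold, in the sense of Dunfield and Thurston \cite{DT}.

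\begin{definition}\label{def:random}
Let $H$ be a handlebody of genus $g\ge2$ and $F=\partial H$. Fix a probability measure on $\Mod(F)$ whose support is finite and generates $\Mod(F)$ as a semigroup. Let $g_1,g_2,\ldots$ be independent elements with this law, and $w_n=g_n\cdots g_1$. The {\em random 3--manifold} is $Y_n=H\cup_{w_n}H$.
\end{definition}

Every closed oriented 3--manifold of Heegaard genus at most $g$ occurs in this way. With probability tending to one, $Y_n$ is a rational homology sphere \cite{DT} and is hyperbolic \cite{Ma}. So the constructions of foliations and orders from positive first Betti number or from essential tori do not apply to it.

\begin{problem}
Does $Y_n$ have a taut foliation? Is its fundamental group left--orderable?
\end{problem}

Both answers are positive.

\begin{theorem}\label{th:main}
There are constants $C,\kappa>0$, depending on $g$ and on the measure, such that with probability at least $1-Ce^{-\kappa n}$ all of the following hold:
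\begin{enumerate}
\item $Y_n$ is not an L--space;
\item $Y_n$ has a taut foliation;
\item $\pi_1(Y_n)$ has a nonabelian representation to $\SLt$ and is left--orderable.
\end{enumerate}
In particular, $Y_n$ is a counterexample to Conjecture \ref{conj} with probability at most $Ce^{-\kappa n}$.
\end{theorem}

\subsection{}
The foliations are obtained by surgery on a link. Let $X$ be the exterior of a link in a rational homology sphere, with boundary tori $T_1,\ldots,T_r$. Fix flat structures on them. An oriented surface in $X$ has {\em straight boundary} if it meets each $T_i$ in a nonempty family of coherently oriented closed geodesics. Given such a surface $S$, a surface $D$ transverse to $S$ is {\em adapted} to $S$ if some component of $S\setminus D$ has positive genus and meets every $T_i$.

\begin{theorem}\label{th:links}
Suppose that $X$ is irreducible. Let $S$ be a connected surface with straight boundary, of slope $\sigma_i$ on $T_i$, which minimizes the Thurston norm. Let $D$ be a surface with straight boundary which is adapted to $S$, and assume $p_i:=D\cdot\sigma_i\neq0$ for all $i$. Set
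$$k=2\chi_-(D)+\max_i|p_i|+2.$$
If the oriented slopes $\alpha_i$ on $T_i$ satisfy
$$S\cdot\alpha_i>0\quad\text{and}\quad D\cdot\alpha_i\le -k\,(S\cdot\alpha_i)\qquad(i=1,\ldots,r),$$
then the Dehn filling $X(\alpha_1,\ldots,\alpha_r)$ has a taut foliation.
\end{theorem}

The slopes can be chosen independently on the different tori. Moreover, $k$ depends only on one auxiliary surface, which need not be incompressible. This uniformity lets us apply the theorem in manifolds of unbounded complexity. If $S$ has genus at least 2 then adapted surfaces exist in every homology class with $p_i\neq 0$ (Lemma \ref{lem:adapted}). For the hyperbola above we get the following.

\begin{corollary}\label{cor:hyperbola}
Let $L\subset S^3$ be a two--component link with linking number $l\neq0$. Suppose that a connected norm--minimizing surface of genus at least 2 has straight boundary with finite slopes $s_1,s_2$ (so that $s_1s_2=l^2$). Then $S^3_{d_1,d_2}(L)$ has a taut foliation for all rational $(d_1,d_2)$ sufficiently close to $(s_1,s_2)$ with $(d_1-s_1)(d_2-s_2)<0$.
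\end{corollary}

\subsection{}
A long random word contains any given subword many times. A subword alone cannot force a foliation or an order, since it also occurs in gluing maps of $S^3$. The main additional property we use is homological: a class which extends over one of the handlebodies decays exponentially as it is transported towards the core of that handlebody. The paper is arranged as follows.

In section \ref{s:prelim} we collect the results that we quote and define this decay property.

In section \ref{s:links} we prove Theorem \ref{th:links}.

In section \ref{s:fol} we insert large opposite twists along two homologous curves. The decay gives a surface $D$ with $\chi_-(D)/|p_i|$ bounded, so a twist of bounded length produces a foliation.

In section \ref{s:ord} we insert a large twist along a separating curve. Here the decay controls the representation varieties of both handlebodies near the trivial representation.

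In section \ref{s:random} we find both subwords at suitable places of a random word and prove Theorem \ref{th:main}. Section \ref{s:examples} contains the proof of Corollary \ref{cor:hyperbola} and two examples.

\subsection{}
Taut foliations on fillings near the boundary slope of a taut surface were built by Roberts \cite{Ro} for fibered knots, by Kalelkar and Roberts \cite{KaR} for fibered links, and by Li and Roberts \cite{LR} for all nontrivial knots in $S^3$. The interval in \cite{LR} depends on a whole sutured hierarchy. Theorem \ref{th:links} is in this tradition. The use of a handle in a leaf to absorb holonomy is classical, see \cite{Ga2}. For recent work on surgeries on two--bridge links see \cite{SZ,LN}.

Culler and Dunfield \cite{CD} and Herald and Zhang \cite{HZ} obtained orders on Dehn fillings by deforming abelian representations at a root of the Alexander polynomial. Section \ref{s:ord} is a uniform version of that idea, combined with the Lyapunov--Perron construction of stable manifolds. The choice of good positions in section \ref{s:random} follows the usual argument for Pliss times.

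Our method needs a random walk which acts nontrivially on homology. It does not cover random walks on the Torelli group.

\section{Taut surfaces and Heegaard splittings}\label{s:prelim}

\subsection{Foliations and orders}
For a compact oriented surface, $\chi_-$ is the sum of $\max(0,-\chi)$ over its components. The Thurston norm $x$ on $H_2(X,\partial X)$ is the minimum of $\chi_-$ over embedded representatives; it is homogeneous and subadditive \cite{Th}. If $X$ is a link exterior in a rational homology sphere, then a class in $H_2(X,\partial X)$ is determined by its boundary. A sutured manifold $(N,\gamma)$ is taut if $N$ is irreducible and $R_\pm(\gamma)$ are incompressible and norm--minimizing in $H_2(N,\gamma)$.

\begin{theorem}[{\cite[Theorem 4.2]{Ga}}]\label{th:gabai}
Let $(N,\gamma)$ be a connected taut sutured manifold, where $\gamma$ is a nonempty union of annuli. Then $N$ has a foliation tangent to $R_\pm(\gamma)$ and transverse to $\gamma$, without Reeb annuli on $\gamma$, such that every leaf meets a closed transversal or a transverse arc from $R_-(\gamma)$ to $R_+(\gamma)$.
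\end{theorem}

We work with topological foliations. They can be isotoped to have smooth leaves and continuous tangent planes \cite{Cal}, so a rational homology sphere with a taut one is not an L--space \cite{OS,Bow,KR}.

\begin{theorem}[\cite{BRW}]\label{th:brw}
If $Y$ is a closed oriented irreducible 3--manifold and $\pi_1(Y)$ has a nontrivial homomorphism to a left--orderable group, for example to $\SLt$, then $\pi_1(Y)$ is left--orderable.
\end{theorem}

\subsection{The curve graph}
Let $d$ be the distance in the curve graph of $F$. The {\em disk set} of a handlebody bounded by $F$ consists of the essential curves which bound disks in it. The disk set of $H$ is denoted by $\Dd$.

\begin{lemma}\label{lem:distance}
Let $Q$ be a connected, oriented, properly embedded incompressible surface whose boundary is nonempty and essential.

(a) If $Q$ lies in a handlebody and is not boundary parallel, then $\partial Q$ is at distance at most $1-\chi(Q)$ from the disk set.

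(b) If $Q$ lies in $F\times[1,2]$, meets both ends, and misses essential curves $c_1\times1$ and $c_2\times2$, then $d(c_1,c_2)\le2-\chi(Q)$.
\end{lemma}

Part (a) is due to Hartshorn and Scharlemann \cite{Har,Sch}. Part (b) has the same proof. Unless $Q$ is a vertical annulus, it has a boundary compression. This leaves a component which meets both ends, has larger $\chi$, and has boundary disjoint from the old one.

\begin{theorem}[\cite{Ma,LMW}]\label{th:maher}
For every $R$, the probability that $d(\Dd,w_n\Dd)\le R$ decays exponentially in $n$.
\end{theorem}

In particular, by Haken's lemma, $Y_n$ is irreducible outside an event of exponentially small probability.

\subsection{Notations}\label{ss:notation}
Choose standard generators $a_1,b_1,\ldots,a_g,b_g$ of $\pi_1(F)$ such that the $b_i$ are meridians of $H$. They identify $V=H^1(F;\BR)$ with $(\BR^2)^g$, with its Euclidean norm and its symplectic form $\omega$. A mapping class $f$ acts on $V$ by $\rho(f)=(f^{-1})^*$. We write $\tau_c$ for the Dehn twist along $c$.

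Let $\Gg\subset\Mod(F)$ be the finite set consisting of the support of our measure and its inverses. A {\em side} is a finite sequence $\ff=(f_0,\ldots,f_{J-1})$ in $\Gg$. It defines a handlebody $H(\ff)$: take copies $F_0,\ldots,F_J$ of $F$, join $F_j$ to $F_{j+1}$ by the mapping cylinder of $f_j$, and attach $H$ to $F_J$. Its boundary is $F_0=F$. Let $E_j\subset V$ be the Lagrangian subspace of classes on $F_j$ which extend over the handlebody bounded by $F_j$. Thus $\rho(f_j)E_j=E_{j+1}$. We put $E(\ff)=E_0$.

\begin{definition}\label{def:tame}
For $K,\delta>0$, a side is {\em $(K,\delta)$--tame} if
$$\big\|\rho(f_{l-1}\cdots f_j)|_{E_j}\big\|\le K\,e^{\delta j/4}\,e^{-\delta(l-j)}\qquad\text{for all }0\le j\le l\le J.$$
\end{definition}

For two sides and $\varphi\in\Mod(F)$ set $Y(\ff^-,\varphi,\ff^+)=H(\ff^-)\cup_\varphi H(\ff^+)$.

Write $V=V'\oplus V''$ and $u=(u',u'')$, where $V'$ is the first factor $\BR^2$.

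\begin{definition}
A pair $(E^-,E^+)$ of Lagrangians is {\em elliptic} if the map
\begin{equation}\label{eq:elliptic}
E^-\oplus E^+\to V'\oplus V'',\qquad (u,v)\mapsto(u',\,u''-v'')
\end{equation}
is an isomorphism, and the linear map $A\colon V'\to V'$, defined by $Au'=v'$ whenever $u''=v''$, has $|\tr A|<2$.
\end{definition}

Here $\det A=1$, since $E^\pm$ are Lagrangian. So $A$ has no real eigenvectors. It follows that $E^-\cap E^+=0$. Furthermore, if $0\ne z\in V'$ is written as $z=u-v$ with $u\in E^-$ and $v\in E^+$, then $u''=v''$, and
\begin{equation}\label{eq:selflink}
\omega(u,z)=\omega(u',u'-Au')\neq0.
\end{equation}

Ellipticity is an open condition. For an example, let $\iota$ exchange the coordinates of $\BR^2$, let $A$ be the rotation by $\pi/2$, and take
\begin{align*}
V^-&=\{u:\ u^2=\iota u^1,\ u^i\in\BR\times0\text{ for }i>2\},\\
V^+&=\{u:\ u^2=\iota A^{-1}u^1,\ u^i\in0\times\BR\text{ for }i>2\}.
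\end{align*}
Fix compact neighborhoods $\Uu^\pm$ of $V^\pm$ in the Lagrangian Grassmannian such that every pair in $\Uu^-\times\Uu^+$ is elliptic. We call a pair of sides {\em $(K,\delta)$--good} if both are $(K,\delta)$--tame and $E(\ff^\pm)\in\Uu^\pm$.

\section{Taut foliations on surgeries on links}\label{s:links}

In subsections \ref{ss:stacks} and \ref{ss:filling}, $X$ is an irreducible link exterior in a rational homology sphere.

\subsection{Stacks}\label{ss:stacks}
Let $W$ be a torus with one hole, with disjoint arcs $\beta_1,\ldots,\beta_r\subset\partial W$.

\begin{definition}
Let $\Sigma\subset X$ be a surface with straight boundary. A {\em stack of thickness $m$} for $\Sigma$ is an embedded $B=W\times[0,m]\subset X$ such that $B\cap T_i=\beta_i\times[0,m]$ and $B\cap\Sigma=W\times\{0,1,\ldots,m\}$, with all these sheets co--oriented upwards. The {\em excess} of $\Sigma$ is $\epsilon(\Sigma)=\chi_-(\Sigma)-x([\Sigma])$.
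\end{definition}

Let $s$ be the largest number of components of $\partial\Sigma$ on one torus, and suppose $m\ge s$. Cut $X$ along $\Sigma$ and remove $B$. This gives a sutured manifold $N(\Sigma,B)$. Each of $R_\pm$ is a copy of $\Sigma$ with $m$ sheets removed. The annuli of $\gamma$ are made of rectangles on $\partial X$ and rectangles on the vertical frontier of $B$. Since $m\ge s$, every annulus contains a rectangle of the second kind.

The next lemma says that making $\Sigma$ taut costs at most one sheet for each unit of excess.

\begin{lemma}\label{lem:excess}
Suppose that $\Sigma$ has a stack $B$ of thickness $m\ge\epsilon(\Sigma)+s$. Then for some $j\le\epsilon(\Sigma)$ there is a surface $\Sigma^*$ without closed components, with the stack $B^*=W\times[j/2,\,m-j/2]$, such that $N(\Sigma^*,B^*)$ is taut. Its boundary is obtained from $\partial\Sigma$ by passing $j$ times to the cores of the complementary annuli.
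\end{lemma}

\begin{proof}
Closed components are trivial in $H_2(X,\partial X)$, and we delete them whenever they appear. This does not increase the excess. Every remaining component contains a sheet of the stack, so $\chi_-(\Sigma)=-\chi(\Sigma)$. Since $\Sigma\cup B\cup\partial X$ is connected, $N=N(\Sigma,B)$ is irreducible.

Suppose that $N$ is not taut. We claim that $N$ contains an oriented surface $R'$ without spheres, bounded by the oriented cores of $\gamma$, with
$$\chi(R')>\chi(R_+)=\chi(R_-).$$
If $R_+$ or $R_-$ is compressible, compress it. Otherwise consider a component of $N$ which is not taut. It is not a product ball, so its $R_\pm$ contain no disks and its sutures are incompressible. Take a surface in the class of $R_+$ with smaller $\chi_-$ than $R_+$, or the same for $R_-$. Cap off its inessential boundary curves, join adjacent oppositely oriented boundary curves by annuli, and delete spheres. There are no essential disks, so $\chi_-$ does not increase, and now it equals $-\chi$. Keeping $R_+$ (respectively $R_-$) in the other components proves the claim.

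Put
$$\Sigma'=R'\cup\big(W\times\{\tfrac12,\tfrac32,\ldots,m-\tfrac12\}\big).$$
Its boundary consists of the cores of the annuli $\partial X\setminus\partial\Sigma$, so $[\Sigma']=[\Sigma]$. It has the stack $W\times[\frac12,m-\frac12]$, with $m\ge s$ sheets, and so it has no disk components. Finally $\chi(\Sigma')-\chi(\Sigma)=\chi(R')-\chi(R_+)>0$. Thus the excess has dropped by at least one and the thickness by exactly one. The excess is nonnegative, so the process stops after at most $\epsilon(\Sigma)$ steps.
\end{proof}

\subsection{From stacks to foliations}\label{ss:filling}

\begin{proposition}\label{prop:stack}
Let $\Sigma$ have a stack of thickness $m$. Let $(\mu_i,\sigma_i)$ be a basis of $H_1(T_i)$, where $\mu_i$ is a simple closed curve which contains a vertical arc of $\beta_i\times[0,m]$ and always crosses $\partial\Sigma$ positively. Suppose that
$$0<|\Sigma\cdot\sigma_i|<m-\epsilon(\Sigma)\qquad\text{for all } i.$$
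Then the filling of $X$ along the slopes $\mu_i+t_i\sigma_i$ has a taut foliation whenever $t_i\in\BQ$ and $\Sigma\cdot(\mu_i+t_i\sigma_i)\le0$ for all $i$.
\end{proposition}

\begin{proof}
We have $s\le\max|\Sigma\cdot\sigma_i|$. By Lemma \ref{lem:excess} we may therefore assume that $\Sigma$ has no closed components, that $N=N(\Sigma,B)$ is taut, and that $m>|\Sigma\cdot\sigma_i|$. The same curves $\mu_i$ serve for the new surface. We foliate $\partial X$, $N$ and $B$ in turn.

{\em The boundary.} Fix $i$ and drop it from the notation. Put $\ell=\Sigma\cdot\mu$, $p=\Sigma\cdot\sigma$ and $\ell'=-tp$. By assumption $\ell'\ge\ell$. Foliate $T$ by circles parallel to $\partial\Sigma$, transverse to $\mu$ and horizontal on $\beta\times[0,m]$. Choose the transverse measure which restricts to the height on this rectangle.

On the universal cover of $T$, parametrize a lift $\tilde\mu$ of $\mu$ by this measure, and parametrize the lifts $\tilde\mu+j\sigma$ by translation. The deck transformation $\mu$ acts by $y\mapsto y+\ell$, and the holonomy from one lift to the next is $y\mapsto y-p$. Let $I$ be a very short interval. Choose an increasing homeomorphism $\theta$ of $\BR$ with
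$$\theta(y+\ell)=\theta(y)+\ell',$$
which has slope one outside $I+\ell\BZ$. The map
\begin{equation}\label{eq:holonomy}
y\mapsto\theta^{-1}(\theta(y)-p)
\end{equation}
agrees with $y\mapsto y-p$ outside the translates of an interval of length $|p|+|I|<m$. Place $I$ so that this interval lies on the vertical arc of $\beta\times[0,m]$. By changing the foliation only inside this rectangle, keeping it transverse to the vertical arcs, we make its holonomy equal to \eqref{eq:holonomy}.

The function $\theta(y)+jp$ on the lines $\tilde\mu+j\sigma$ is constant along the new leaves. The deck transformations $\mu$ and $\sigma$ change it by $\ell'$ and $p$. Hence the new foliation of $T$ is conjugate to a linear one, and its leaves are closed curves of slope $\mu+t\sigma$. Extend it over the filling torus by meridian disks.

{\em The sutured manifold.} Foliate $N$ by Theorem \ref{th:gabai}. On each annulus of $\gamma$ the foliation is the suspension of a homeomorphism of an interval. After an isotopy we can concentrate this homeomorphism in one rectangle of the frontier of $B$, and make the foliation agree with the given one on the rectangles in $\partial X$.

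{\em The stack.} We now have a foliation outside $B$. The top and bottom of $B$ lie in leaves. On $\partial W\times[0,m]$ the foliation is the suspension of an increasing homeomorphism $h$ of $[0,m]$. The maps $h$ and $h^2$ have the same fixed points and move all other points in the same direction. Thus $h^2=aha^{-1}$ for some increasing homeomorphism $a$, and $h=aha^{-1}h^{-1}$. The curve $\partial W$ is the commutator of two free generators of $\pi_1(W)$. Sending them to $a$ and $h$ defines a suspension foliation of $B$ which extends the given one.

{\em Tautness.} The cores of the filling tori are closed transversals. Every leaf which meets $B$ reaches $\beta_1\times[0,m]$, and hence meets the first core. This applies to the leaves containing the components of $R_\pm$. So a transverse arc in $N$ from $R_-$ to $R_+$ can be closed up by paths in these leaves and a positive arc of the core. The resulting loop can be perturbed to a closed transversal. By Theorem \ref{th:gabai} every leaf meets a closed transversal.
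\end{proof}

\begin{proof}[Proof of Theorem \ref{th:links}]
Since $D$ is adapted, $S\setminus D$ contains a copy of $W$ meeting $T_i$ in $\beta_i$. The surface $S$ is incompressible, as it is connected and norm--minimizing and has $\chi<0$. Surger $D$ along innermost disks in $S$ until no circle of $D\cap S$ is trivial in $S$, and delete spheres. This keeps $D$ off $W$ and does not increase $\chi_-(D)$.

Let $\Sigma$ be the oriented cut--and--paste sum of $D$ with $k$ parallel copies of $S$. Its boundary is straight up to isotopy, and the copies of $W$ form a stack of thickness $k-1$. Since $k>|p_i|$, each component of $\Sigma$ with boundary contains a sheet, and is not a disk. A sphere in $\Sigma$ would contain an innermost disk lying in $S$ or in $D$, and both cases are excluded. Therefore
$$\chi_-(\Sigma)=-\chi(\Sigma)\le\chi_-(D)+k\,x([S]).$$
On the other hand $x([\Sigma])\ge k\,x([S])-\chi_-(D)$ by the triangle inequality. So $\epsilon(\Sigma)\le2\chi_-(D)$, and
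$$(k-1)-\epsilon(\Sigma)>|p_i|=|\Sigma\cdot\sigma_i|.$$

Complete $\sigma_i$ to a basis by a class $\mu_i$ with $S\cdot\mu_i>0$ and $D\cdot\mu_i>0$; this is possible as $p_i\ne0$. The geodesic in this class through $\beta_i$ crosses $\partial\Sigma$ positively. Each $\alpha_i$ is a positive multiple of some $\mu_i+t_i\sigma_i$, and $\Sigma\cdot\alpha_i=D\cdot\alpha_i+k\,S\cdot\alpha_i\le0$. Proposition \ref{prop:stack} applies.
\end{proof}

\subsection{Adapted surfaces of linear size}\label{ss:linear}
A {\em linear model} on a finite polyhedron $P$ is a homomorphism $e\mapsto\phi_e$ from $H^1(P;\BZ)$ to the group of piecewise linear maps $P\to\BR/\BZ$, such that $\phi_e$ represents $e$. A linear model on a subpolyhedron extends to $P$: apply homotopy extension to a basis of $H^1(P;\BZ)$. All the maps $\phi_e$ are linear on the simplices of one triangulation. So if $P$ is a 3--manifold, a generic level set of $\phi_e$ is a surface dual to $e$ with at most $C|e|$ cells. Here $|\cdot|$ is any fixed norm and $C$ does not depend on $e$.

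\begin{lemma}\label{lem:adapted}
Let $X_0$ be a compact oriented 3--manifold, and let $T_1,\ldots,T_r$ be some of its boundary tori. Fix a linear model on the rest of $\partial X_0$. Let $S\subset X_0$ be a connected surface of genus at least 2 whose boundary lies on the $T_i$ and is straight. Then there is $C$ with the following property. Every $e\in H^1(X_0;\BZ)$ which is nonzero on all boundary slopes of $S$ is dual to a surface $D$ with at most $C|e|$ cells, which is adapted to $S$, is straight on the $T_i$, and meets the rest of $\partial X_0$ in a prescribed generic level set of the model.
\end{lemma}

\begin{proof}
Choose a subsurface $S_2$ in the interior of $S$, of genus two with one boundary circle, and join it to each $T_i$ by an arc in $S$. The union of $S_2$, the arcs and the $T_i$ maps onto a wedge of $r+2$ tori. This map collapses the arcs and the part of $S_2$ outside two disjoint one--holed tori. Pull back the linear maps of these tori to $\BR/\BZ$, and extend this and the given model to a linear model on $X_0$.

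Let $D$ be a generic level set of $\phi_e$. It is straight on the $T_i$, misses the arcs, and meets $S_2$ in two families of parallel coherently oriented circles. The two curves are disjoint and homologically independent, and their multiplicities satisfy $n_2\le n_1\le C|e|$.

If $n_2>0$, join the positive sides of the two families by an arc in $S_2$, and attach $n_2$ nested bands along it. We get two families of the same kind, with multiplicities $n_1-n_2$ and $n_2$. Each band lowers the total number of circles by one. So this Euclidean algorithm uses at most $n_1+n_2$ bands, and ends with parallel copies of at most one nonseparating curve. Their complement in $S_2$ has a component of positive genus which contains $\partial S_2$.

Now thicken $S$ to $S\times[-1,1]$. In one half insert the trace of these band moves into $D$, and in the other half its mirror image. The class of $D$ is unchanged, the number of cells is still linear in $|e|$, and the result is adapted to $S\times0$.
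\end{proof}

\section{Twisting along homologous curves}\label{s:fol}

\subsection{}
Let $c_1\subset F$ be the curve $a_1$. Choose a homologous curve $c_2$ with $d(c_1,c_2)\ge5$. One can take the image of $c_1$ under a high power of a pseudo--Anosov element of the Torelli group \cite{MM}. Let $X_0$ be the exterior of $(c_1\times1)\cup(c_2\times2)$ in $F\times[0,3]$. Let $T_1,T_2$ be its boundary tori, and $\sigma_i$ the slope on $T_i$ cut out by $F\times i$.

Since the curves are homologous, some oriented surface in $X_0$ has boundary $\sigma_1\cup\sigma_2$. Since they are not null--homologous, both boundary curves lie on one component. Fix a connected such surface $S$ of least genus, and put $R=3-\chi(S)$. Orient the $\sigma_i$ as $\partial S$, and orient the meridians $\mu_i$ so that $S\cdot\mu_i=1$.

\begin{lemma}\label{lem:S}
Let $X$ be obtained by attaching handlebodies to both ends of $X_0$. Suppose that $c_1$ and $c_2$ are at distance at least $R$ from both disk sets. Then $X$ is irreducible, $S$ is norm--minimizing in $X$, and $S$ has genus at least 2.
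\end{lemma}

\begin{proof}
Put $G_i=(F\times i)\cap X$ for $i=1,2$. A compressing disk for $G_i$ would give a curve in one of the disk sets disjoint from $c_i$. So the $G_i$ are incompressible. They cut $X$ into two handlebodies and a copy of $F\times[1,2]$, hence $X$ is irreducible.

Take an incompressible norm--minimizing surface in the class of $S$ with boundary $\sigma_1\cup\sigma_2$. Let $P$ be its component containing $\sigma_1$, so that $\chi(P)\ge\chi(S)$. Isotope $P$ so that its boundary lies in the middle piece, and so that it meets the $G_i$ in circles which are essential in both surfaces. Each piece $Q$ of $P$ is then incompressible and has $\chi(Q)\ge\chi(S)$.

If a piece lying in a handlebody were not boundary parallel, Lemma \ref{lem:distance}(a) would put $c_1$ or $c_2$ within distance $2-\chi(S)<R$ of a disk set. So all such pieces are boundary parallel. Thus $P$ misses spines of both handlebodies and can be isotoped into $X_0$. It follows that $P$ contains $\sigma_2$, and that $\chi(P)=\chi(S)$ by the choice of $S$. Hence $S$ is norm--minimizing.

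Since $P$ is connected and contains both $\sigma_i$, one of its pieces joins the two ends of $F\times[1,2]$. Lemma \ref{lem:distance}(b) gives $5\le2-\chi(S)$. As $-\chi(S)$ is twice the genus, the genus is at least 2.
\end{proof}

\subsection{}

\begin{theorem}\label{th:fol}
For all $K,\delta$ there is $N_0$ with the following property. Let $(\ff^-,\ff^+)$ be a $(K,\delta)$--good pair such that $c_1,c_2$ are at distance at least $R$ from the disk sets of $H(\ff^\pm)$. Then $Y(\ff^-,\tau_{c_2}^{-N}\tau_{c_1}^{N},\ff^+)$ has a taut foliation for all $N\ge N_0$.
\end{theorem}

\begin{proof}
The constants $C_0,C_1,\ldots$ below depend on $K$, $\delta$ and the data already fixed, but not on the sides or their lengths.

Let $X=H(\ff^-)\cup X_0\cup H(\ff^+)$. It is a link exterior in $Y(\ff^-,\mathrm{id},\ff^+)$, which is a rational homology sphere because $E(\ff^-)\cap E(\ff^+)=0$. Our manifold is the filling of $X$ along
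$$\alpha_1=\mu_1+\varepsilon N\sigma_1,\qquad\alpha_2=\mu_2-\varepsilon N\sigma_2,$$
where the sign $\varepsilon$ depends only on orientation conventions. Note that $S\cdot\alpha_i=1$.

Let $z\in V'$ be Poincar\'e dual to $c_1$. The Lagrangians are rational, so for some integer $q>0$ we can write $qz=u-v$ with integral $u\in E(\ff^-)$ and $v\in E(\ff^+)$. By \eqref{eq:selflink} and the compactness of $\Uu^\pm$,
$$|u|+|v|\le C_0q,\qquad |v(c_1)|=|u(c_1)|\ge q/C_0.$$
On $X_0$, add to the pull--back of $v$ the class dual to $q$ copies of the annulus $c_1\times[0,1]$, suitably oriented. The resulting class restricts to $u$ on $F\times0$ and to $v$ on $F\times3$. So it extends to a class $e\in H^1(X;\BZ)$. We have $e(\sigma_1)=-e(\sigma_2)=\pm v(c_1)$ and $|e(\mu_i)|\le C_1q$. Replacing $e$ by $-e$ if necessary, we get
\begin{equation}\label{eq:ealpha}
e(\alpha_i)\le C_1q-Nq/C_0\qquad(i=1,2).
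\end{equation}

Fix a linear model on $F$. Extend it, once and for all, over $H$ and over the finitely many mapping cylinders of the elements of $\Gg$. By tameness with $j=0$, the restriction of $e$ to the surface $F_l$ of either side has norm at most $KC_0q\,e^{-\delta l}$. These norms are summable. So the level sets of the models at a common generic value form surfaces in $H(\ff^\pm)$ with at most $C_2q$ cells in total. Join them by the surface in $X_0$ given by Lemma \ref{lem:adapted}.

We obtain a surface $D$ dual to $e$, with straight boundary and adapted to $S$, such that $\chi_-(D)\le C_3q$. The number $k$ of Theorem \ref{th:links} is then at most $C_4q$. By \eqref{eq:ealpha}, $D\cdot\alpha_i\le-k$ as soon as $N\ge C_0(C_1+C_4)$, and this bound does not involve $q$. The other hypotheses of Theorem \ref{th:links} hold by Lemma \ref{lem:S}.
\end{proof}

\section{Twisting along a separating curve}\label{s:ord}

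\subsection{Small representations of a tame side}
Let $\fg=\mathfrak{sl}_2(\BR)=\BR Z\oplus\mathfrak p$ be a Cartan decomposition, normalized so that $\Ad(e^{tZ})$ rotates $\mathfrak p$ by the angle $t$. We refer to these maps as {\em rotations}, and give $\fg$ a rotation invariant Euclidean norm. We describe a representation $\pi_1(F)\to\SLt$ close to the trivial one by the logarithms of the images of $a_1,b_1,\ldots,a_g,b_g$. These form a point of $\fg^{2g}=V\otimes\fg$.

\begin{lemma}\label{lem:stable}
For all $K,\delta$ there are $r_0,C>0$ such that every $(K,\delta)$--tame side $\ff$ admits a map
$$s\colon\{\xi\in E(\ff)\otimes\fg:\ |\xi|<r_0\}\to V\otimes\fg,\qquad |s(\xi)-\xi|\le C|\xi|^2,$$
whose values are representations of $\pi_1(F)$ which extend over $H(\ff)$. The map $s$ commutes with rotations, and extends holomorphically to the complex ball with the same estimate.
\end{lemma}

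\begin{proof}
Lift each element of $\Gg$ to a mapping class of $F$ minus a disk, hence to an automorphism of the free group on the $a_i,b_i$. Each $f_j$ then defines an invertible analytic germ $\Phi_j$ of $(V\otimes\fg,0)$. It commutes with rotations, preserves the set of representations of $\pi_1(F)$, and has derivative $\rho(f_j)\otimes\mathrm{id}$. Only finitely many germs occur. The representations which extend over $H$ are given by $b_1=\ldots=b_g=1$, so they form the linear space $E_J\otimes\fg$. We therefore look for sequences with
$$x_{j+1}=\Phi_j(x_j),\qquad x_J\in E_J\otimes\fg.$$

Write $x_j=y_j+z_j$ with $y_j\in E_j\otimes\fg$ and $z_j\in E_j^\perp\otimes\fg$. The equations become
$$y_{j+1}=P_jy_j+B_jz_j+q_j(x_j),\qquad z_{j+1}=Q_jz_j+q_j'(x_j),\qquad z_J=0.$$
Here the $B_j$ are uniformly bounded, and $q_j,q'_j$ vanish to second order, uniformly in $j$. Put $P_{l,j}=P_{l-1}\cdots P_j$, and define $Q_{l,j}$ in the same way. The form $\omega$ identifies $E_j^\perp\cong V/E_j$ isometrically with the dual of $E_j$, and then $Q_{l,j}^{-1}$ is the transpose of $P_{l,j}$. So both satisfy the bound of Definition \ref{def:tame}. With $y_0=\xi$, the equations are equivalent to
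\begin{align}
z_j&=-\sum_{l=j}^{J-1}Q_{l+1,j}^{-1}\,q_l'(x_l),\label{eq:z}\\
y_l&=P_{l,0}\,\xi+\sum_{j=0}^{l-1}P_{l,j+1}\big(B_jz_j+q_j(x_j)\big).\label{eq:y}
\end{align}

Use the norm $\|x\|=\max_je^{\delta j/2}|x_j|$ on sequences. Given a small $x$, define $z$ by \eqref{eq:z} and then $y$ by \eqref{eq:y}. Below $C$ denotes various constants which do not depend on the side. Since $|q_l(x_l)|+|q_l'(x_l)|\le C\|x\|^2e^{-\delta l}$, we get
$$|z_j|\le C\|x\|^2e^{-3\delta j/4}$$
and
$$|y_l-P_{l,0}\xi|\le C\|x\|^2\sum_{j<l}e^{\delta j/4}e^{-\delta(l-j)}e^{-3\delta j/4}\le C\|x\|^2e^{-\delta l/2}.$$
The same sums show that $x\mapsto y+z$ has Lipschitz constant at most $Cr$ on the ball of radius $r$. Also $|P_{l,0}\xi|\le K|\xi|e^{-\delta l}$. So for $|\xi|<r_0$, with $r_0$ independent of the side, this map has a unique small fixed point, and its norm is at most $2K|\xi|$.

Set $s(\xi)=x_0=\xi+z_0$. Uniqueness gives the equivariance. The iteration converges uniformly for complex $\xi$ as well, which gives the holomorphic extension.
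\end{proof}

\subsection{}
Let $c\subset F$ be the separating curve $[a_1,b_1]$.

\begin{theorem}\label{th:ord}
For all $K,\delta$ there is $N_0$ such that, for every $(K,\delta)$--good pair and all $N\ge N_0$, the group $\pi_1(Y(\ff^-,\tau_c^N,\ff^+))$ has a nonabelian representation to $\SLt$.
\end{theorem}

\begin{proof}
Let $s^\pm$ be the maps of Lemma \ref{lem:stable}. The derivative at zero of
$$(\xi^-,\xi^+)\mapsto\big(s^-(\xi^-)',\ s^-(\xi^-)''-s^+(\xi^+)''\big)$$
is the isomorphism \eqref{eq:elliptic} tensored with $\fg$. So for every small $x\in V'\otimes\fg=\fg^2$ there is a unique small pair $(\xi^-,\xi^+)$ which is sent to $(x,0)$. It gives representations
\begin{equation}\label{eq:two}
(x,\,x'')\qquad\text{and}\qquad(\Aa(x),\,x'')
\end{equation}
of $\pi_1(F)$ which extend over $H(\ff^-)$ and $H(\ff^+)$ respectively.

The germ $\Aa$ commutes with rotations and has derivative $A\otimes\mathrm{id}$. By Lemma \ref{lem:stable} and the compactness of $\Uu^\pm$, it is holomorphic and bounded on a complex ball, with radius and bound independent of the sides. The matrix $A$ ranges over a compact set of elliptic elements of $SL_2(\BR)$. Put $\Gamma(x)=[e^{x_1},e^{x_2}]$; this is the image of $c$. Both points in \eqref{eq:two} satisfy the surface relation, so
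$$\Gamma(\Aa(x))=\Gamma(x).$$
The twist $\tau_c^N$ conjugates $a_1,b_1$ by $c^{\pm N}$ and fixes the other generators. By van Kampen's theorem it suffices to find $x$ with $\Gamma(x)\ne1$ and
\begin{equation}\label{eq:glue}
\Aa(x)=\Ad(\Gamma(x))^{\pm N}x.
\end{equation}

Rescale by $x=ty$, and put
$$\Aa_t(y)=t^{-1}\Aa(ty),\qquad \Mm_t=\{y:\ t^{-2}\log\Gamma(ty)=Z\}.$$
On bounded sets of $y$ both formulas extend analytically to $t=0$, with $\Aa_0=A\otimes\mathrm{id}$ and $\Mm_0=\{[y_1,y_2]=Z\}$. Since $[y_1,y_2]$ is Killing--orthogonal to $y_1$ and $y_2$, the set $\Mm_0$ consists of the bases of $\mathfrak p$ with a fixed determinant. The bracket $\fg^2\to\fg$ is a submersion at these points, and rotations act freely on them. Thus $\Mm_0\cong SL_2(\BR)$, and its quotient by rotations is the hyperbolic plane. On this quotient $\Aa_0$ is a nontrivial elliptic isometry. It has one fixed point, and 1 is not an eigenvalue of its derivative there.

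Near this point the quotients of the $\Mm_t$ by rotations form a smooth family of surfaces, and $\Aa_t$ acts on them. By the implicit function theorem the fixed point persists for $0\le t\le t_0$. So there are continuous functions $y(t)\in\Mm_t$ and $\vartheta(t)\in\BR$ with
$$\Aa_t(y(t))=\Ad(e^{\vartheta(t)Z})\,y(t),\qquad|\vartheta(t)-\vartheta(0)|<1.$$
By the uniform bounds on $\Aa$ and Cauchy's estimates, $t_0>0$ can be chosen independently of the sides.

For $x=t\,y(t)$ we have $\Gamma(x)=e^{t^2Z}$. Therefore \eqref{eq:glue} holds if $\vartheta(t)\mp Nt^2\in2\pi\BZ$. When $Nt_0^2>2\pi+1$, the intermediate value theorem gives such a $t$ in $(0,t_0]$.
\end{proof}

\section{Random Heegaard splittings}\label{s:random}

\subsection{Random symplectic matrices}

\begin{lemma}\label{lem:matrices}
There is $\delta>0$ with the following property. For every $\eta>0$ and every Lagrangian $V_0$ there is a compact set $\mathcal C$ of Lagrangians transverse to $V_0$ such that, for all large $L$ and every Lagrangian $E$, with probability at least $1-\eta$ one has
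$$\rho(w_L)E\in\mathcal C\qquad\text{and}\qquad|\rho(w_L)u|\ge e^{2\delta L}|u|\quad\text{for all }u\in E.$$
\end{lemma}

\begin{proof}
The matrices generate $Sp_{2g}(\BZ)$, which is Zariski dense in $Sp_{2g}(\BR)$. We use three standard consequences, see \cite{GM,BL,BQ}.

(i) The Lyapunov exponents satisfy $\lambda_1>\ldots>\lambda_g>0$.

(ii) If $\mathrm{Jac}_E$ denotes the factor by which a map multiplies volumes in $E$, then $\frac1L\log\mathrm{Jac}_E\,\rho(w_L)$ tends to $\lambda_1+\ldots+\lambda_g$ in probability, uniformly in $E$. This is Furstenberg's law of large numbers for the primitive part of $\Lambda^gV$.

(iii) The law of $\rho(w_L)E$ converges, uniformly in $E$, to the unique stationary measure, which gives no mass to proper subvarieties.

The least singular value of $\rho(w_L)|_E$ is at least $\mathrm{Jac}_E\,\rho(w_L)/\|\Lambda^{g-1}\rho(w_L)\|$. The denominator has exponential growth rate $\lambda_1+\ldots+\lambda_{g-1}$. So (i) and (ii) give the expansion, with $\delta=\lambda_g/3$. By (iii) we can take for $\mathcal C$ the complement of a small neighborhood of the subvariety of Lagrangians which are not transverse to $V_0$.
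\end{proof}

The lemma and Theorem \ref{th:maher} apply equally to the walk with increments $g_i^{-1}$. We fix one $\delta$ which works for both walks.

\subsection{Regular positions}\label{ss:regular}
Choose $b$ with $\|\rho(f)\|\le e^b$ for all $f\in\Gg$, and put
$$\beta=\frac{\delta}{4(b+2\delta)},\qquad\eta=\frac{\beta}{100}.$$
Apply Lemma \ref{lem:matrices} to the original walk with $V_0=V^-$, and to the inverse walk with $V_0=V^+$. We get compact sets $\mathcal C^\pm$ and a common length $L$.

Divide $g_1,\ldots,g_n$ into $T=\lfloor n/L\rfloor$ {\em blocks} of length $L$ and a remainder. By {\em position} $t$ we mean the place after the $t$--th block. It has a left side $(g_{tL}^{-1},\ldots,g_1^{-1})$ and a right side $(g_{tL+1},\ldots,g_n)$. Let $E_t^-$ and $E_t^+$ be their Lagrangians. The matrix of the $t$--th block sends $E_{t-1}^-$ to $E_t^-$. Call this block {\em left--bad} unless it expands every vector of $E^-_{t-1}$ by at least $e^{2\delta L}$ and $E_t^-\in\mathcal C^-$. Call the position $t\ge 1$ {\em left--regular} if, for every $l\le t$, at most $\beta l$ of the $l$ blocks preceding it are left--bad. This depends only on the first $t$ blocks. Define {\em right--bad} and {\em right--regular} symmetrically, reading the word from the right.

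\begin{lemma}\label{lem:regular}
(a) There is $K_0$ such that at every left--regular position $t$ the left side is $(K_0,\delta)$--tame and $E_t^-\in\mathcal C^-$.

(b) Outside an event of exponentially small probability, at most $T/50$ of the positions $t\ge1$ are not left--regular.

The same statements hold on the right.
\end{lemma}

\begin{proof}
(a) Since $\beta<1$, the last block is not left--bad, so $E_t^-\in\mathcal C^-$. Transport $E^-_{t-j}$ back to the position $t-l$, where $j\le l$. Each left--bad block multiplies norms by at most $e^{bL}$, and each other block by at most $e^{-2\delta L}$. The total factor is at most
$$\exp\big(L(-2\delta(l-j)+(b+2\delta)\beta l)\big)\le\exp\big(L(\delta j/4-\delta(l-j))\big).$$
Incomplete blocks only affect the constant.

(b) Given the earlier blocks, a block is left--bad with probability at most $\eta$. By Azuma's inequality there are at most $2\eta T$ such blocks, outside an event of exponentially small probability. Each irregular position is the right end of an interval of blocks in which the proportion of left--bad ones exceeds $\beta$. Choosing these intervals greedily from the right, we cover the irregular positions by disjoint intervals of this kind. Their total length is at most $2\eta T/\beta=T/50$.
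\end{proof}

\begin{lemma}\label{lem:word}
Fix a word of length $mL$ in the support of the measure. Outside an event of exponentially small probability, there is $t\in[T/3,2T/3]$ such that the blocks $t+1,\ldots,t+m$ spell this word, the position $t$ is left--regular, and the position $t+m$ is right--regular.
\end{lemma}

\begin{proof}
Let $I_t$ be the indicator of the event that these blocks spell the word, and let $q>0$ be its mean. Let $I'_t$ be any indicator which depends only on the first $t$ blocks. Along each residue class of $t$ modulo $m$, the variables $(I_t-q)I'_t$ are bounded martingale differences. So by Azuma's inequality
$$\Big|\sum_{T/3\le t\le2T/3}(I_t-q)I'_t\Big|\le qT/50$$
outside an event of exponentially small probability.

Taking $I'_t=1$, we find at least $qT/4$ occurrences of the word when $T$ is large. Taking for $I'_t$ the indicator that $t$ is not left--regular, and using Lemma \ref{lem:regular}(b), we see that at most $qT/25$ occurrences begin at such a position. Reading from the right, at most $qT/25$ occurrences end at a position which is not right--regular. Since $2/25<1/4$, some occurrence remains.
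\end{proof}

\subsection{}

\begin{proof}[Proof of Theorem \ref{th:main}]
The Lagrangians $V^\pm$ are rational. So each is spanned by the Poincar\'e duals of $g$ disjoint curves. Let $h_\pm$ be the product of the Dehn twists along these curves. Then $\rho(h_\pm)-\mathrm{id}$ has kernel and image $V^\pm$. Hence, as $|M|\to\infty$, the map $\rho(h_\pm)^M$ moves all Lagrangians transverse to $V^\pm$ towards $V^\pm$, uniformly on compact sets. Fix a positive multiple $M$ of $L$ such that
$$\rho(h_-)^M\,\mathcal C^-\subset\Uu^-,\qquad\rho(h_+)^{-M}\,\mathcal C^+\subset\Uu^+.$$
Express $h_\pm$, $\tau_{c_1}$, $\tau_{c_2}^{-1}$ and $\tau_c$ as words in the support of the measure. Adding the word for $h_\pm^M$ at the boundary of a $(K_0,\delta)$--tame side gives a $(K,\delta)$--tame side, for some fixed $K$. Only now choose $N$: let it be a multiple of $L$ which exceeds the constants $N_0$ of Theorems \ref{th:fol} and \ref{th:ord} for these $K$ and $\delta$.

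Let $\varphi$ be either $\tau_{c_2}^{-N}\tau_{c_1}^N$ or $\tau_c^N$. The word for $h_+^M\varphi\,h_-^M$ has length divisible by $L$. By Lemmas \ref{lem:regular} and \ref{lem:word}, outside an event of exponentially small probability we can write
$$Y_n=Y(\ff^-,\varphi,\ff^+)$$
for a $(K,\delta)$--good pair. Here $\ff^-$ is the left side at a position $t\in[T/3,2T/3]$, extended by $h_-^M$, and $\ff^+$ is obtained in the same way on the right.

The disk set of $H(\ff^-)$ is $h_-^Mw_{tL}\Dd$, and
$$d(c_i,\,h_-^Mw_{tL}\Dd)\ge d(\Dd,w_{tL}\Dd)-d(h_-^{-M}c_i,\Dd).$$
The last term is a constant. By Theorem \ref{th:maher}, outside an event of exponentially small probability the left hand side is at least $R$ for all $t\in[T/3,2T/3]$ simultaneously. The same holds for $H(\ff^+)$.

With the first choice of $\varphi$, Theorem \ref{th:fol} gives a taut foliation on $Y_n$. This proves (2), and (1) follows from \cite{OS,Bow,KR}. With the second choice, Theorem \ref{th:ord} gives a nonabelian representation to $\SLt$. We may assume that $Y_n$ is irreducible, by Theorem \ref{th:maher}. Then Theorem \ref{th:brw} proves (3).
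\end{proof}

\section{Examples}\label{s:examples}

\subsection{}
We return to links in $S^3$.

\begin{proof}[Proof of Corollary \ref{cor:hyperbola}]
The exterior $X$ is irreducible because $l\ne0$. Let $S$ be the given surface, and let $n_1,n_2$ be its intersection numbers with the meridians $m_1,m_2$. The slopes are finite, so $n_i\ne0$, and $s_1=-ln_2/n_1$, $s_2=-ln_1/n_2$. Orient the curves $\sigma_i$ as $\partial S$. In $H_1(X;\BQ)$ they are nonzero multiples of $n_1m_2-n_2m_1$, with opposite signs. Choose $e\in H^1(X;\BZ)$ with $e(\sigma_1)>0>e(\sigma_2)$.

By Lemma \ref{lem:adapted}, Theorem \ref{th:links} applies to both $e$ and $-e$. In each case the allowed slopes on $T_i$ form an interval with endpoint $s_i$. The side on which it lies is determined by the sign of $\pm e(\sigma_i)$, by the same rule on both tori. This gives the two required quadrants.
\end{proof}

\begin{example}
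Some hypothesis on the genus is needed. The components of the $(4,6)$ torus link, whose set $\ls$ is drawn in \cite{GN}, cobound an annulus with slopes $(6,6)$. Twisting along this annulus shows that the surgery with coefficients $(6+1/N,\,6-1/N)$ is $S^3$ for every $N\neq0$. These points tend to $(6,6)$ inside the quadrants of Corollary \ref{cor:hyperbola}.
\end{example}

\begin{example}
The results of sections \ref{s:fol} and \ref{s:ord} are not limited to random words. Let $\psi_\pm$ be mapping classes such that $\rho(\psi_\pm)$ have no eigenvalues on the unit circle. Suppose that their expanding Lagrangians lie in the interiors of $\Uu^\pm$, and that their contracting Lagrangians are transverse to the Lagrangian of $H$. Writing $\psi_\pm^{-1}$ as words in $\Gg$, the powers $\psi_\pm^{-j}$ give pairs of sides which are $(K,\delta)$--good for all large $j$, with fixed $K$ and $\delta$. By Theorem \ref{th:ord} there is one $N_0$ such that the gluing maps
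$$\psi_+^{-j}\,\tau_c^N\,\psi_-^{j}\qquad(N\ge N_0,\ j\gg0)$$
all give manifolds whose groups have nonabelian representations to $\SLt$. Whenever such a manifold is irreducible, its group is left--orderable.
\end{example}

\begin{thebibliography}{99}

\bibitem{BQ} Y. Benoist, J.-F. Quint. Random walks on reductive groups. Springer, 2016.

\bibitem{BL} P. Bougerol, J. Lacroix. Products of random matrices with applications to Schr\"odinger operators. Birkh\"auser, 1985.

\bibitem{Bow} J. Bowden. Approximating $C^0$--foliations by contact structures. Geom. Funct. Anal. {\bf 26} (2016).

\bibitem{BC} S. Boyer, A. Clay. Foliations, orders, representations, L--spaces and graph manifolds. Adv. Math. {\bf 310} (2017).

\bibitem{BGW} S. Boyer, C. McA. Gordon, L. Watson. On L--spaces and left--orderable fundamental groups. Math. Ann. {\bf 356} (2013).

\bibitem{BRW} S. Boyer, D. Rolfsen, B. Wiest. Orderable 3--manifold groups. Ann. Inst. Fourier {\bf 55} (2005).

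\bibitem{Cal} D. Calegari. Leafwise smoothing laminations. Algebr. Geom. Topol. {\bf 1} (2001).

\bibitem{CD} M. Culler, N. Dunfield. Orderability and Dehn filling. Geom. Topol. {\bf 22} (2018).

\bibitem{Dun} N. Dunfield. Floer homology, group orderability, and taut foliations of hyperbolic 3--manifolds. Geom. Topol. {\bf 24} (2020).

\bibitem{DT} N. Dunfield, W. Thurston. Finite covers of random 3--manifolds. Invent. Math. {\bf 166} (2006).

\bibitem{Ga} D. Gabai. Foliations and the topology of 3--manifolds. J. Differential Geom. {\bf 18} (1983).

\bibitem{Ga2} D. Gabai. Taut foliations of 3--manifolds and suspensions of $S^1$. Ann. Inst. Fourier {\bf 42} (1992).

\bibitem{GM} I. Goldsheid, G. Margulis. Lyapunov indices of a product of random matrices. Russian Math. Surveys {\bf 44} (1989).

\bibitem{GN} E. Gorsky, A. N\'emethi. On the set of L--space surgeries for links. Adv. Math. {\bf 333} (2018).

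\bibitem{HRRW} J. Hanselman, J. Rasmussen, S. Rasmussen, L. Watson. L--spaces, taut foliations, and graph manifolds. Compos. Math. {\bf 156} (2020).

\bibitem{Har} K. Hartshorn. Heegaard splittings of Haken manifolds have bounded distance. Pacific J. Math. {\bf 204} (2002).

\bibitem{HZ} C. Herald, X. Zhang. A note on orderability and Dehn filling. Proc. Amer. Math. Soc. {\bf 147} (2019).

\bibitem{Ju} A. Juh\'asz. A survey of Heegaard Floer homology. In: New ideas in low dimensional topology, World Scientific, 2015.

\bibitem{KaR} T. Kalelkar, R. Roberts. Taut foliations in surface bundles with multiple boundary components. Pacific J. Math. {\bf 273} (2015).

\bibitem{KR} W. Kazez, R. Roberts. $C^0$ approximations of foliations. Geom. Topol. {\bf 21} (2017).

\bibitem{LR} T. Li, R. Roberts. Taut foliations in knot complements. Pacific J. Math. {\bf 269} (2014).

\bibitem{LMW} A. Lubotzky, J. Maher, C. Wu. Random methods in 3--manifold theory. Proc. Steklov Inst. Math. {\bf 292} (2016).

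\bibitem{LN} Q. Lyu, Z. Nie. L--space surgeries on $(1,1)$--knots in $S^1\times S^2$. arXiv:2608.30925

\bibitem{Ma} J. Maher. Random Heegaard splittings. J. Topol. {\bf 3} (2010).

\bibitem{MM} H. Masur, Y. Minsky. Geometry of the complex of curves I: Hyperbolicity. Invent. Math. {\bf 138} (1999).

\bibitem{Ne} A. N\'emethi. Links of rational singularities, L--spaces and LO fundamental groups. Invent. Math. {\bf 210} (2017).

\bibitem{OS} P. Ozsv\'ath, Z. Szab\'o. Holomorphic disks and genus bounds. Geom. Topol. {\bf 8} (2004).

\bibitem{Ro} R. Roberts. Taut foliations in punctured surface bundles, I and II. Proc. London Math. Soc. {\bf 82} and {\bf 83} (2001).

\bibitem{SZ} D. Santoro, H. Zhou. On L--space surgeries on two--bridge links. arXiv:2606.27145

\bibitem{Sch} M. Scharlemann. Proximity in the curve complex: boundary reduction and bicompressible surfaces. Pacific J. Math. {\bf 228} (2006).

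\bibitem{Th} W. Thurston. A norm for the homology of 3--manifolds. Mem. Amer. Math. Soc. {\bf 59} (1986), no. 339.

\end{thebibliography}
\end{document}
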